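\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\pfstep}[1]{\smallskip\noindent{\it #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\om}{\omega}
\newcommand{\bo}{\bar\omega}
\newcommand{\bp}{\bar\psi}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Averaging on the diffusive time scale]{Averaging on the diffusive time scale\\ for the two-dimensional Navier--Stokes equations\\ without symmetry}
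\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A planar fluid of small viscosity $\nu$ that starts at a stable steady Euler flow is expected to drift through a family of such flows on the time scale $\nu^{-1}$, following a diffusion equation averaged over its own streamlines.

We prove this for single-cell flows in smooth simply connected domains with free boundary conditions, assuming neither symmetry nor smallness. First, we solve the averaged equation: locally in time for stable data, and globally near the first eigenfunction. Second, our main result shows that the Navier--Stokes vorticity follows this solution for times of order $\nu^{-1}$, with the optimal error $O(\nu)$. The streamlines move by an amount of order one during this time. We handle this with dynamically defined action angle variables, an idea taken from the work of Chaturvedi and Luk on the Vlasov--Poisson system.
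\end{abstract}
\maketitle

\section{Introduction}
Let $D\subset\R^2$ be a bounded simply connected domain with smooth boundary, dilated so that $|D|=\pi$. Consider the Navier--Stokes equations with free boundary conditions:
\begin{equation}\label{eq:NS}
\begin{split}
&\rd_t\om+\{\psi,\om\}=\nu\Delta\om,\qquad -\Delta\psi=\om,\\
&\psi=\om=0\ \text{ on }\rd D,\qquad \om|_{t=0}=\om_{\mathrm{in}}.
\end{split}
\end{equation}
Here $\{f,g\}=\rd_2f\,\rd_1g-\rd_1f\,\rd_2g$, and the velocity is $(\rd_2\psi,-\rd_1\psi)$. For $\om_{\mathrm{in}}\in L^2$ there is a unique global solution, which is continuous in $L^2$ and smooth for $t>0$. The inviscid limit on bounded time intervals is classical \cite{Bardos,Lions}.

Suppose that $\om_{\mathrm{in}}$ is a stable steady solution of the Euler equations. Then the flow hardly changes while $\nu t\ll1$, and it has died out when $\nu t\gg1$. The whole evolution thus takes place in the slow time $\tau=\nu t$.

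\begin{question}\label{q}
Does $\om(\tau/\nu)$ converge as $\nu\to0$? If so, which equation governs the limit?
\end{question}

For a radial flow in a disc the nonlinearity vanishes, and the answer is the heat equation. In other domains the heat flow does not preserve steady Euler flows. The expected answer is then an averaging principle: the limit $\bo=-\Delta\bp$ should be a steady Euler flow for each $\tau$, and should satisfy
\begin{equation}\label{eq:avg}
\bo=F(\tau,\bp),\qquad P_{\bp(\tau)}\big(\rd_\tau\bo-\Delta\bo\big)=0,\qquad \bp=\bo=0\ \text{ on }\rd D,
\end{equation}
where $P_{\bp}$ is the average over the level curves of $\bp$. Principles of this kind go back to Batchelor \cite{Batchelor}, Grad--Hogan \cite{GH} and Rhines--Young \cite{RY}. Equation \eqref{eq:avg} is nonlinear and nonlocal, since the curves are part of the unknown. To our knowledge, neither its solvability nor its validity has been proved, apart from cases in which the nonlinearity of \eqref{eq:NS} vanishes on the limit and the heat flow is an exact solution.

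We answer Question~\ref{q} for stable flows with a single cell. Fix $\alpha=\frac14$ and let $B$ be the unit disc. Norms $\|\cdot\|$ and inner products $\ip{\cdot,\cdot}$ without subscript are those of $L^2(D)$.

\begin{definition}
A function $\psi\in C^2(\overline D)$ vanishing on $\rd D$ is \textbf{unimodal} if its only critical point in $\overline D$ is an interior nondegenerate maximum $x_\psi$. We then set
\[
A(x)=|\{\psi>\psi(x)\}|,\quad \rho=\sqrt{A/\pi},\quad T=\oint\frac{dl}{|\nabla\psi|},\quad Pf=\frac1T\oint\frac{f\,dl}{|\nabla\psi|},
\]
where the integrals are over the streamline through $x$. If $\om=-\Delta\psi$ is constant on streamlines, we write $\om=\Omega(A)=W(\rho)$ and call $W$ the \textbf{profile}. We view $W$ as an even function on $[-1,1]$, or as a radial function on $B$.
\end{definition}

Thus $A$ is the action, $T$ is the period, and $P$ is the orthogonal projection of $L^2$ onto the functions of $\psi$.

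\begin{definition}\label{def:stable}
A \textbf{stable state} is a unimodal $\psi\in C^{5,\alpha}(\overline D)$ such that $\om=-\Delta\psi=F(\psi)$, where $F\in C^1([0,\max\psi])$, $F(0)=0$, $F'>0$, and
\begin{equation}\label{eq:stable}
\int_D|\nabla\phi|^2>\int_DF'(\psi)\,|(I-P)\phi|^2\qquad\text{for all }\phi\in H^1_0(D)\setminus\{0\}.
\end{equation}
It is \textbf{compatible} if $\Delta\om=0$ on $\rd D$, that is, if $F''(0)=0$.
\end{definition}

Condition \eqref{eq:stable} is the refinement of Arnold's criterion \cite{Arnold} found in \cite{Lin,WG}. We write $\mathcal C^l$ for the parabolic H\"older space with $l$ derivatives in space and $l/2$ in time. A \textbf{regular solution} of \eqref{eq:avg} on $[0,\tau_1]$ is a family of stable states $\bp(\tau)$ that is bounded in $C^{5,\alpha}$, is Lipschitz in $\tau$ with values in $C^{2,\alpha}$, has profile in $\mathcal C^{3+\alpha}([0,\tau_1]\times\overline B)$, and satisfies \eqref{eq:avg}. Let $\lambda_1$ be the first Dirichlet eigenvalue of $D$ and $\phi_1>0$ the normalized eigenfunction.

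Our first result concerns the averaged equation.

\begin{theorem}\label{thm:avg}
Let $\psi_0$ be a compatible stable state and $\om_0=-\Delta\psi_0$.
\begin{enumerate}
\item (Local existence and uniqueness) There is a unique maximal regular solution of \eqref{eq:avg} with $\bp(0)=\psi_0$, defined on an interval $[0,\tau_*)$ with $\tau_*>0$.
\item (Global existence) Suppose that $\phi_1$ is unimodal. For every $K$ there is $\epsilon=\epsilon(D,K)>0$ such that $\tau_*=\infty$ whenever
\begin{equation}\label{eq:near}
\|\psi_0\|_{C^{5,\alpha}}\le K\|\om_0\|,\qquad \|\om_0\|^2\le(\lambda_1+\epsilon)\|\nabla\psi_0\|^2 .
\end{equation}
\end{enumerate}
\end{theorem}

Our main result is that this solution is the inviscid limit.

\begin{theorem}[Inviscid limit on the diffusive time scale]\label{thm:main}
Let $\bp$ be as in Theorem~\ref{thm:avg} and let $0<\tau_1<\tau_*$. There are $c,C>0$, independent of $\nu$, such that the following holds for the solution $\om$ of \eqref{eq:NS} whenever $\nu+\|\om_{\mathrm{in}}-\om_0\|\le c$.
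\begin{enumerate}
\item (Convergence) We have
\begin{equation}\label{eq:main}
\begin{split}
\sup_{0\le t\le\tau_1/\nu}\|\om(t)-\bo(\nu t)\|^2+\nu\int_0^{\tau_1/\nu}\|\nabla(\om(t)&-\bo(\nu t))\|^2\,dt\\
&\le C\big(\nu^2+\|\om_{\mathrm{in}}-\om_0\|^2\big).
\end{split}
\end{equation}
\item (Optimality) If $\sup_{t\le\tau_1/\nu}\|\om(t)-\bo(\nu t)\|=o(\nu)$ along a sequence $\nu\to0$, then $\bo$ solves the heat equation on $[0,\tau_1]$.
\item (Convergence for all time) If $\tau_*=\infty$, then $\sup_{t\ge0}\|\om(t)-\bo(\nu t)\|\to0$ as $\nu\to0$ and $\om_{\mathrm{in}}\to\om_0$ in $L^2$.
\end{enumerate}
\end{theorem}

We comment on the hypotheses.

\begin{remark}[Examples]
Suppose that $\rd D$ has positive curvature. By Cabr\'e--Chanillo \cite{CC}, a positive solution of $-\Delta\psi=F(\psi)\ge0$ with zero boundary values and $-\Delta-F'(\psi)\ge0$ has a single critical point, which is nondegenerate. With Hopf's lemma, this shows that $\phi_1$ is unimodal.

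Now take $F=\lambda\tanh$ with any $\lambda>\lambda_1$, and let $\psi_0$ be the positive solution. Since $F'(c)<F(c)/c$ for $c>0$, we have $-\Delta-F'(\psi_0)>0$. Hence $\psi_0$ is a compatible stable state. It satisfies \eqref{eq:near} when $\lambda$ is close to $\lambda_1$, because this branch bifurcates from $\phi_1$.

For these data the limit is not the heat flow unless $D$ is a disc. Indeed, the heat equation gives $\rd_\tau\bp=-\bo$, so \eqref{eq:e} below yields $F''(\psi_0)(I-P)|\nabla\psi_0|^2=0$. Then $|\nabla\psi_0|$ is constant on $\rd D$, and $D$ is a disc by Serrin's theorem \cite{Serrin}.
\end{remark}

\begin{remark}[What is not proved]
We do not treat no-slip conditions, flows with separatrices, or data that stay at a fixed distance from the steady states as $\nu\to0$. Outside the regime \eqref{eq:near} we do not know whether $\tau_*=\infty$.
\end{remark}

\subsection{Ideas of proof}

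\subsubsection{Dynamical action angle variables}
In the slow time, the transport operator is $\mathfrak D=\rd_\tau+\nu^{-1}\{\psi,\cdot\}$. If $A_0$ is the action of the initial flow, then $\mathfrak DA_0=\nu^{-1}\{\psi(\tau)-\psi(0),A_0\}$ has size $\tau/\nu$. Frozen variables therefore give direct control only for $t\ll\nu^{-1/2}$.

Chaturvedi and Luk \cite{CL} met the same obstruction for a gas of size $\varepsilon$ in a Kepler potential. They passed from time $\varepsilon^{-1/2}$ to almost $\varepsilon^{-1}$ by building the action angle variables from the nonlinear potential. The action then changes only through the \emph{time derivative} of the potential, which is estimated separately.

We use this idea with the stream function in place of the potential. The action of the evolving flow satisfies
\begin{equation}\label{eq:DA}
\mathfrak DA=\rd_\tau A=-T(I-P)\rd_\tau\psi .
\end{equation}
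The right-hand side contains no $\nu^{-1}$ and has zero average on each streamline. In \cite{CL} the time derivative is controlled by phase mixing. Here, for the limit flow, it solves an elliptic equation whose operator is positive by \eqref{eq:stable}.

\subsubsection{The averaged equation}
By \eqref{eq:DA}, equation \eqref{eq:avg} becomes
\begin{equation}\label{eq:Omega}
\rd_\tau\Omega=\rd_a(\Gamma T\,\rd_a\Omega),\qquad \Gamma(\tau,a)=\int_0^a\Omega(\tau,a')\,da'.
\end{equation}
The period $T$ is recovered from $\Omega$ by solving a steady Euler problem. The Poisson equation gains two derivatives, and computing $T$ at the stagnation point loses two. The coefficient in \eqref{eq:Omega} is thus as regular as the unknown, which suffices for a fixed point argument.

\subsubsection{The convergence estimate}
We compare $\om$ and $\bo$ through an energy--Casimir functional adapted to $\bp(\tau)$. The Euler dynamics conserves each of its terms, so its derivative contains no $\nu^{-1}$. The derivative does contain a term linear in $\om-\bo$, driven by $e=\rd_\tau\bo-\Delta\bo$. Equation \eqref{eq:avg} says that $e$ has zero mean in the dynamical angle. Integrating $e$ in that angle gives a corrector, of size $\nu$, which cancels the linear term.

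\subsection{Related works}

\subsubsection{Long-time inviscid limits}
Results that reach $t\sim\nu^{-1}$ near shear flows or radial vortices, such as \cite{BMV,GW}, compare the flow with a solution of the heat equation. For concentrated vortices, Gallay--\v Sver\'ak \cite{GS} and Dolce--Gallay \cite{DG} combine Arnold's functional with high order approximate solutions. These works are the closest to our energy estimate. The dipole of \cite{DG} is followed up to times of order $\nu^{-\sigma}$ for any $\sigma<1$.

\subsubsection{Averaging}
For a passive scalar in a given flow, the averaging principle is a theorem of Freidlin--Wentzell \cite{FW}. Our corrector is a perturbed test function in the sense of \cite{Evans}. For recent work on long-time nonlinear dynamics of kinetic equations with trapped orbits, see \cite{CL,Eo,FRS}.

\subsubsection{Steady Euler flows}
Choffrut--\v Sver\'ak \cite{CS} parametrized steady flows in an annulus by the distribution of their vorticity. Proposition~\ref{prop:steady} is a version with finite regularity and a stagnation point. The use of additional Casimirs to exploit \eqref{eq:stable} comes from \cite{Lin,WG}. The monotonicity of the quotient in \eqref{eq:near} is the mechanism of selective decay \cite{FS,MW}.

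\subsection{Outline of the paper}
In \textbf{Section~\ref{sec:aa}} we estimate the action angle variables. In \textbf{Section~\ref{sec:steady}} we construct steady states with a prescribed profile, and in \textbf{Section~\ref{sec:exist}} we solve the averaged equation. The corrector is built in \textbf{Section~\ref{sec:corr}}, and the energy estimates are proved in \textbf{Section~\ref{sec:energy}}. Both theorems are completed in \textbf{Section~\ref{sec:end}}.

\section{Proof of Theorem~\ref{thm:avg}: dynamical action angle variables}\label{sec:aa}

Fix a unimodal $\psi_*\in C^{5,\alpha}$. Let $\mathcal U$ be a small $C^2$ ball around $\psi_*$ among the functions vanishing on $\rd D$, so that its elements are uniformly unimodal. For $\psi\in\mathcal U$ put $M=\max\psi$ and $s=(1-\psi/M)^{1/2}$. A function that is constant on streamlines can be viewed as a function of $x$, of $s$, or of $\rho$. We extend $s\mapsto\rho$ to an odd function and $s\mapsto T$ to an even function on $[-1,1]$.

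\begin{lemma}\label{lem:action}
Let $2\le k\le5$, and let $\psi$ range over a subset of $\mathcal U$ that is bounded in $C^{k,\alpha}$. The following hold uniformly.
\begin{enumerate}
\item As functions of $s$, $T$ is bounded in $C^{k-2,\alpha}$ and $\rho$ is bounded in $C^{k-1,\alpha}$, with $T\gtrsim1$ and $d\rho/ds\gtrsim1$. On $D$ we have $s\approx\rho\approx|x-x_\psi|$, and $s$ and $\rho$ are Lipschitz.
\item If $h$ is even and $0\le m\le k-1$, then $\|h\circ s\|_{C^{m,\alpha}(\overline D)}\approx\|h\|_{C^{m,\alpha}([-1,1])}$. The same holds with $\rho$ in place of $s$.
\item Let $k\ge3$. View any of $T$, $\rho$, $s$ as a function of any of $x$, $s$, $\rho$. Its values for $\psi_1$ and $\psi_2$ differ by $O(\|\psi_1-\psi_2\|_{C^2})$ in $L^\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Away from $x_\psi$ we have $|\nabla\psi|\gtrsim1$. There we parametrize the streamlines by following a fixed smooth transversal vector field from $\rd D$, and the local versions of all the claims follow from the implicit function theorem. It remains to work near $x_\psi$.

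\pfstep{Step~1: Proof of (1)} For $n\in S^1$ and small $r$ of either sign, write
\[
M-\psi(x_\psi+rn)=r^2q(r,n),\qquad \rd_r[\psi(x_\psi+rn)]=-r\,p(r,n).
\]
By Taylor's formula, $p$ and $q$ are weighted averages of $-D^2\psi(x_\psi+\theta rn)[n,n]$ over $\theta\in[0,1]$. They are bounded below, bounded in $C^{k-2,\alpha}$ in $r$, and invariant under $(r,n)\mapsto(-r,-n)$.

The signed function $s=r\sqrt{q/M}$ satisfies $\rd_rs=p/(2\sqrt{Mq})$. Its inverse $r=R(s,n)$ is therefore bounded in $C^{k-1,\alpha}$ in $s$, and $R(-s,-n)=-R(s,n)$. In polar coordinates,
\begin{equation}\label{eq:T}
T(s)=\int_{S^1}\frac{dn}{p(R(s,n),n)},
\end{equation}
which is even and has the stated regularity. By the coarea formula, $dA/ds=2MsT$. Hence
\begin{equation}\label{eq:rho}
\rho=s\,b(s),\qquad b(s)^2=\frac{2M}\pi\int_0^1\theta\,T(\theta s)\,d\theta,\qquad \frac{d\rho}{ds}=\frac{MT}{\pi b}.
\end{equation}
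Together with $|\nabla s|=|\nabla\psi|/(2Ms)\ls1$, this proves (1).

\pfstep{Step~2: Proof of (2)} The Taylor polynomial of $h$ of degree $m$ at $0$ is a polynomial in $s^2=1-\psi/M$, and so it can be discarded. The functions $\mu^{-m-\alpha}h(\mu\,\cdot)$ are then bounded in $C^{m,\alpha}_{\mathrm{loc}}$, uniformly for small $\mu>0$. The functions $\mu^{-1}s(x_\psi+\mu\,\cdot)$ are bounded in $C^{k,\alpha}$ on the annulus $\{1\le|y|\le4\}$.

Composing and scaling back, we find $|\nabla^j(h\circ s)|\ls|x-x_\psi|^{m+\alpha-j}$ for $j\le m$, and that the $C^\alpha$ seminorms of $\nabla^m(h\circ s)$ on dyadic annuli are bounded. This gives one inequality. For the other, restrict $h\circ s$ to the curve $s\mapsto x_\psi+R(s,n)n$. By (1), we may replace $s$ by $\rho$.

\pfstep{Step~3: Proof of (3)} Let $\delta=\|\psi_1-\psi_2\|_{C^2}$. The points $x_{\psi_i}$ and the values $M_i$ differ by $O(\delta)$. Since the third derivatives are bounded, the same is true of $p_i$ and $q_i$, which are moreover Lipschitz in $r$. Thus the $R_i$ differ by $O(\delta)$. By \eqref{eq:T} and \eqref{eq:rho}, so do $T_i$ and $\rho_i$ as functions of $s$.

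Taylor's formula also gives $s_i(x)=|Q_i(x)^{1/2}(x-x_{\psi_i})|$, with uniformly positive matrices satisfying $|Q_1-Q_2|\ls\delta$. Hence $|s_1(x)-s_2(x)|\ls\delta$. The remaining cases follow by composing Lipschitz functions.
\end{proof}

In particular, the profile of a stable state lies in $C^{3,\alpha}$. Part (2), applied to $1-|y|^2$ on $B$, shows that the H\"older norms of even functions and of radial functions are equivalent.

We turn to the angle. Let $X_t$ be the flow of the vector field $\{\psi,\cdot\}$, and let $Y_\theta(x)=X_{\theta T(x)}(x)$ be the translation by $\theta\in\R/\mathbb Z$ in the angle variable. Then
\[
Pf=\int_0^1f\circ Y_\theta\,d\theta,\qquad\text{and we define}\qquad Sf=T\int_0^1(\theta-\tfrac12)\,f\circ Y_\theta\,d\theta .
\]

\begin{lemma}\label{lem:angle}
Let $\psi$ range over a subset of $\mathcal U$ that is bounded in $C^{3,\alpha}$. Then $P$ and $S$ are uniformly bounded on $C^\alpha$, $C^{0,1}$, $C^{1,\alpha}$, $L^2$, $H^1_0$ and $H^{-1}$. For Lipschitz $f$ we have $\{\psi,Sf\}=(I-P)f$ and
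\begin{equation}\label{eq:PS}
\|(P_1-P_2)f\|_{L^\infty}+\|(S_1-S_2)f\|_{L^\infty}\ls\|\psi_1-\psi_2\|_{C^2}\|f\|_{C^{0,1}} .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:action}, $T$ is bounded in $C^{1,\alpha}(\overline D)$. Hence $Y_\theta$ and its inverse $Y_{-\theta}$ are bounded in $C^{1,\alpha}$. They preserve each streamline and the measure $dl/|\nabla\psi|$ on it, so they preserve area. This gives the bounds on the first five spaces. The bound on $H^{-1}$ follows by duality, since $P^*=P$ and $S^*=-S$.

Gr\"onwall's inequality and Lemma~\ref{lem:action}(3) show that the maps $Y_\theta$ for $\psi_1$ and $\psi_2$ differ by $O(\|\psi_1-\psi_2\|_{C^2})$, which gives \eqref{eq:PS}. Finally,
$\{\psi,Sf\}=\int_0^1(\theta-\frac12)\rd_\theta(f\circ Y_\theta)\,d\theta=f-Pf$.
\end{proof}

For an even function $W$ and $\psi\in\mathcal U$, define
\[
\Lambda=\Lambda[W,\psi]=-\frac{T\,W'(\rho)}{2\pi\rho}.
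\]

\begin{lemma}\label{lem:var}
Let $W$ and $\psi\in\mathcal U$ be bounded in $C^{3,\alpha}$, and let $\phi\in C^2(\overline D)$ vanish on $\rd D$. Then $\Lambda$ is bounded in $C^{1,\alpha}$, and
\begin{gather}
\nabla[W(\rho_\psi)]=\Lambda\nabla\psi,\qquad \frac d{d\varepsilon}\Big|_{\varepsilon=0}W(\rho_{\psi+\varepsilon\phi})=\Lambda(I-P)\phi,\label{eq:var}\\
\|\Lambda[W_1,\psi_1]-\Lambda[W_2,\psi_2]\|_{L^\infty}\ls\|W_1-W_2\|_{C^2}+\|\psi_1-\psi_2\|_{C^2},\label{eq:dLambda}\\
\|W_1(\rho_{\psi_1})-W_2(\rho_{\psi_2})\|_{C^{0,1}}\ls\|W_1-W_2\|_{C^1}+\|\psi_1-\psi_2\|_{C^2}.\label{eq:domega}
\end{gather}
\end{lemma}
\begin{proof}
The coarea formula gives $\nabla A=-T\nabla\psi$. For $x\ne x_\psi$ it also gives
\[
\frac d{d\varepsilon}\Big|_{\varepsilon=0}\big|\{\psi+\varepsilon\phi>\psi(x)+\varepsilon\phi(x)\}\big|=\oint\frac{\phi-\phi(x)}{|\nabla\psi|}\,dl=-T(I-P)\phi(x).
\]
At $x=x_\psi$ both sides vanish, since the area is $O(\varepsilon^2)$. This proves \eqref{eq:var}.

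Since $W'(\rho)/\rho=\int_0^1W''(\theta\rho)\,d\theta$, the bound on $\Lambda$ and \eqref{eq:dLambda} follow from Lemma~\ref{lem:action}. For \eqref{eq:domega}, the Lipschitz norm of $(W_1-W_2)(\rho_{\psi_1})$ is $O(\|W_1-W_2\|_{C^1})$. The remaining difference is bounded using Lemma~\ref{lem:action}(3), the first formula in \eqref{eq:var}, and \eqref{eq:dLambda}.
\end{proof}

For a stable state, \eqref{eq:var} shows that $\Lambda=F'(\psi)$. We also define the radial function
\begin{equation}\label{eq:d}
d=\frac{\Gamma T}{4\pi A}=\frac T{2\pi}\int_0^1\theta\,W(\theta\rho)\,d\theta .
\end{equation}
Here $\Gamma=\int_0^A\Omega=\oint|\nabla\psi|\,dl$. The Cauchy--Schwarz and isoperimetric inequalities give $d\ge1$.

\begin{corollary}\label{cor:eq}
Let $\bp(\tau)$ be a family of stable states with the regularity required of a regular solution. Then $\bo$ is Lipschitz in $\tau$ with values in $C^{0,1}$, and for almost every $\tau$,
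\begin{equation}\label{eq:dtomega}
\rd_\tau\bo=(\rd_\tau W)(\rho)+\Lambda(I-P)\rd_\tau\bp,\qquad P\Delta\bo=\big(\dv(d\nabla W)\big)(\rho).
\end{equation}
In particular, \eqref{eq:avg} is equivalent to
\begin{equation}\label{eq:W}
\rd_\tau W=\dv(d\nabla W)\ \text{ in }B,\qquad W=0\ \text{ on }\rd B.
\end{equation}
\end{corollary}
\begin{proof}
The first claim is \eqref{eq:domega}. The map $\bp$ is almost everywhere differentiable in $H^2$, and hence in $C^2$ by compactness of its difference quotients. The first formula then follows from \eqref{eq:var} and \eqref{eq:domega}. For the second, the divergence theorem gives
\[
P\Delta\bo=\rd_a\int_{\{A<a\}}\Delta\bo=\rd_a\Big(\rd_a\Omega\oint|\nabla A|\,dl\Big)=\rd_a(\Gamma T\rd_a\Omega),
\]
which equals $\dv(d\nabla W)$ when $a=\pi|y|^2$. To obtain \eqref{eq:W}, apply $P$ to the first formula and use that $P$ commutes with $\Lambda$.
\end{proof}

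On $\rd D$ we have $\Delta\om=F''(0)|\nabla\psi|^2$. A stable state is therefore compatible if and only if $\dv(d\nabla W)=0$ on $\rd B$. In particular, a regular solution is compatible at all times.

\section{Proof of Theorem~\ref{thm:avg}: steady states with a prescribed profile}\label{sec:steady}

For a stable state, let
\[
\mathcal L=-\Delta-\Lambda(I-P).
\]
By \eqref{eq:stable} and the compactness of $H^1_0\subset L^2$, this operator is coercive on $H^1_0$. Coercivity persists, with a uniform constant, under small changes of $\Lambda$ in $L^\infty$ and of $\psi$ in $C^2$, as long as $\psi$ stays bounded in $C^{3,\alpha}$. Indeed, by \eqref{eq:PS} the projection $P$ is strongly continuous on $L^2$, and hence norm continuous from $H^1_0$ to $L^2$.

The embedding $H^2\subset C^\alpha$, Lemma~\ref{lem:angle} and the Schauder estimates show that $\mathcal L^{-1}$ maps $C^{j,\alpha}$ boundedly to $C^{j+2,\alpha}$ for $j=0,1$.

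\begin{proposition}\label{prop:steady}
Let $\psi_*$ be a stable state with profile $W_*$, and let $K\ge\|W_*\|_{C^{3,\alpha}}$. There are $\eta,\eta'>0$ with the following property. For every even $W$ with
\[
W(1)=0,\qquad \|W\|_{C^{3,\alpha}}\le K,\qquad\|W-W_*\|_{C^2}\le\eta,
\]
the equation $-\Delta\psi=W(\rho_\psi)$ has exactly one solution $\psi[W]\in\mathcal U$ with $\|\psi-\psi_*\|_{C^{2,\alpha}}\le\eta'$. It is a stable state, and
\begin{gather}
\|\psi[W]\|_{C^{5,\alpha}}+\|d[W]\|_{C^{3,\alpha}}\le C(K),\label{eq:high}\\
\|\psi[W_1]-\psi[W_2]\|_{C^{2,\alpha}}+\|d[W_1]-d[W_2]\|_{L^\infty}\le C(K)\|W_1-W_2\|_{C^1}.\label{eq:low}
\end{gather}
\end{proposition}
\begin{proof}
Quantities attached to $\psi_*$ carry a star. The solutions are the fixed points of
\[
\mathcal N(\psi)=\mathcal L_*^{-1}\big[W(\rho_\psi)-\Lambda_*(I-P_*)\psi\big].
\]

\pfstep{Step~1: The set} Suppose that $\psi\in\mathcal U$ and $\|\psi-\psi_*\|_{C^{2,\alpha}}\le1$. By Lemma~\ref{lem:action} with $k=2$, the bracket is bounded in $C^{1,\alpha}$. Hence $\|\mathcal N(\psi)\|_{C^{3,\alpha}}\le K'$ for some $K'=K'(K)\ge\|\psi_*\|_{C^{3,\alpha}}$. For small $\eta'$ define
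\[
\mathcal X=\{\psi:\ \psi|_{\rd D}=0,\ \|\psi-\psi_*\|_{C^{2,\alpha}}\le\eta',\ \|\psi\|_{C^{3,\alpha}}\le K'\}\subset\mathcal U .
\]
This set is convex, is closed in $C^{2,\alpha}$, and contains every fixed point in the $\eta'$ ball.

\pfstep{Step~2: Contraction} Let $\psi_0,\psi_1\in\mathcal X$, $\phi=\psi_1-\psi_0$ and $\psi_\sigma=\psi_0+\sigma\phi$. By \eqref{eq:var},
\[
\begin{split}
Z&:=W(\rho_{\psi_1})-W(\rho_{\psi_0})-\Lambda_*(I-P_*)\phi\\
&=\int_0^1\big[\Lambda[W,\psi_\sigma](I-P_{\psi_\sigma})-\Lambda_*(I-P_*)\big]\phi\,d\sigma .
\end{split}
\]
The second expression, \eqref{eq:PS} and \eqref{eq:dLambda} give $\|Z\|_{L^\infty}\ls(\eta+\eta')\|\phi\|_{C^2}$. The first expression and \eqref{eq:domega} give $\|Z\|_{C^{0,1}}\ls\|\phi\|_{C^2}$. By interpolation,
\[
\|\mathcal N(\psi_1)-\mathcal N(\psi_0)\|_{C^{2,\alpha}}\ls\|Z\|_{C^\alpha}\ls(\eta+\eta')^{1-\alpha}\|\phi\|_{C^2}.
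\]
Moreover, $\mathcal N(\psi_*)-\psi_*=\mathcal L_*^{-1}[(W-W_*)(\rho_*)]$ is $O(\eta)$ in $C^{2,\alpha}$. If $\eta'$ is small and $\eta\ll\eta'$, then $\mathcal N$ is a $\frac12$-contraction of $\mathcal X$.

\pfstep{Step~3: Properties of the fixed point} Changing $W$ changes $\mathcal N$ by $O(\|W_1-W_2\|_{C^1})$ in $C^{2,\alpha}$. With Lemma~\ref{lem:action}(3) and \eqref{eq:d}, this gives \eqref{eq:low}.

By Lemma~\ref{lem:action}, a bound on $\psi$ in $C^{k,\alpha}$ with $k=3$ or $4$ gives a bound on $W(\rho_\psi)$ in $C^{k-1,\alpha}$, and hence on $\psi$ in $C^{k+1,\alpha}$. Thus $\psi$ is bounded in $C^{5,\alpha}$, and then $T$ and $d$ are bounded in $C^{3,\alpha}$. Finally, $\Lambda>0$ and \eqref{eq:stable} hold for small $\eta,\eta'$, by \eqref{eq:dLambda} and the persistence of coercivity.
\end{proof}

\section{Proof of Theorem~\ref{thm:avg}: solving the averaged equation}\label{sec:exist}

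We use two linear estimates \cite[Chapter~IV, Theorems~5.2 and~10.1]{LSU}. Let $d\ge1$ and $d,\nabla d\in\mathcal C^{1+\alpha}([0,1]\times\overline B)$. The constants depend only on these norms, and in (b) also on $\delta$.
\begin{enumerate}
\item[(a)] If $V_0\in C^{3,\alpha}$ and $V_0=\dv(d(0)\nabla V_0)=0$ on $\rd B$, then the Dirichlet problem for $\rd_\tau V=\dv(d\nabla V)$ with data $V_0$ has a unique solution, and $\|V\|_{\mathcal C^{3+\alpha}}\ls\|V_0\|_{C^{3,\alpha}}$.
\item[(b)] If $V\in\mathcal C^{3+\alpha}([0,\delta]\times\overline B)$ vanishes on $\rd B$ and $\rd_\tau V-\dv(d\nabla V)=h$, then $\|V(\delta)\|_{C^{3,\alpha}}\ls\|V\|_{L^\infty}+\|h\|_{\mathcal C^{1+\alpha}}$.
\end{enumerate}

\subsection{Local existence}

\begin{proposition}\label{prop:local}
Let $\psi_*$ be a stable state and $K_1\ge\|\psi_*\|_{C^{5,\alpha}}$. There are $\delta,\eta_1>0$ such that every compatible stable state with $\|\psi_0\|_{C^{5,\alpha}}\le K_1$ and $\|\psi_0-\psi_*\|_{C^{2,\alpha}}\le\eta_1$ launches a regular solution on $[0,\delta]$. The norms of this solution are bounded independently of $\psi_0$, and
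\begin{equation}\label{eq:dtime}
\|d(\tau)-d(\tau')\|_{C^j}\le C|\tau-\tau'|^{1-j/3}\qquad\text{for real }j\in[0,3].
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:action}, the profile $W_0$ and the coefficient $d_0$ of $\psi_0$ are bounded in $C^{3,\alpha}$ in terms of $K_1$. We can therefore fix $K=K(K_1)\ge\|W_*\|_{C^{3,\alpha}}$ so that the solution in (a) with data $W_0$ has norm at most $K$ whenever $d(0)=d_0$ and
\begin{equation}\label{eq:dclose}
\|d-d_0\|_{\mathcal C^{1+\alpha}}+\|\nabla(d-d_0)\|_{\mathcal C^{1+\alpha}}\le1 .
\end{equation}
The compatibility condition in (a) is that of $\psi_0$.

Take $\eta,\eta'$ from Proposition~\ref{prop:steady} for this $K$. If $\eta_1\le\eta'$ is small, then $W_0$ is close to $W_*$ in $L^\infty$. By interpolation $\|W_0-W_*\|_{C^2}\le\eta/2$, and so $\psi_0=\psi[W_0]$.

Let $\mathcal W$ be the set of radial $W$ on $[0,\delta]\times\overline B$ with $W(0)=W_0$, $W|_{\rd B}=0$ and $\|W\|_{\mathcal C^{3+\alpha}}\le K$. It is convex and compact in $C([0,\delta];C^1)$. For $W\in\mathcal W$,
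\[
\|W(\tau)-W_0\|_{C^2}\ls K\delta^{1/2},\qquad \|W(\tau)-W(\tau')\|_{C^1}\ls K|\tau-\tau'| .
\]
Hence $d(\tau)=d[W(\tau)]$ is defined for small $\delta$. Interpolating between \eqref{eq:high} and \eqref{eq:low} gives \eqref{eq:dtime} with $C=C(K)$.

Extend $d$ to $[0,1]$ by $d(\tau)=d(\delta)$ for $\tau>\delta$. Since
\[
\tfrac23>\tfrac{1+\alpha}2,\qquad \tfrac13>\tfrac\alpha2,\qquad 2+\alpha<3,
\]
the cases $j=0,1,2,2+\alpha$ of \eqref{eq:dtime} imply \eqref{eq:dclose} for small $\delta$.

The solution $V$ given by (a) is radial by uniqueness, so it belongs to $\mathcal W$. The map $W\mapsto V$ is continuous by \eqref{eq:low}, compactness, and uniqueness for the linear problem. Schauder's theorem provides a fixed point. By Proposition~\ref{prop:steady} and Corollary~\ref{cor:eq}, $\bp(\tau)=\psi[W(\tau)]$ is a regular solution.
\end{proof}

\subsection{Global existence near the first eigenfunction}

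We test \eqref{eq:avg} with $\bp$ and with $\bo$, both of which are constant on streamlines. This gives
\begin{equation}\label{eq:EZ}
\frac d{d\tau}\|\nabla\bp\|^2=-2\|\bo\|^2,\qquad\frac d{d\tau}\|\bo\|^2=-2\|\nabla\bo\|^2 .
\end{equation}
Since $\|\bo\|^2\le\|\nabla\bo\|\|\nabla\bp\|$, the quotient $Q=\|\bo\|^2/\|\nabla\bp\|^2$ is nonincreasing.

\begin{proposition}\label{prop:global}
Under the hypotheses of Theorem~\ref{thm:avg}(2), $\psi_0$ launches a regular solution on $[0,\infty)$.
\end{proposition}
\begin{proof}
Let $\psi_*=\phi_1/\lambda_1$. For this state $\Lambda_*=\lambda_1$ and
\[
\ip{\mathcal L_*\phi,\phi}=\big(\|\nabla\phi\|^2-\lambda_1\|\phi\|^2\big)+\lambda_1\|P_*\phi\|^2 .
\]
Both terms vanish only if $\phi=0$, so $\psi_*$ is stable. Also $e^{-\lambda_1\tau}\psi_*$ solves \eqref{eq:avg}.

Put $K_*=\|W_*\|_{C^{3,\alpha}}+1$, and choose $K_1$ larger than both $K$ and the constant $C(K_*)$ in \eqref{eq:high}. Let $\mathcal G_\epsilon$ be the set of compatible stable states with
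\[
\|\om\|=1,\qquad\|\psi\|_{C^{5,\alpha}}\le K_1,\qquad Q\le\lambda_1+\epsilon .
\]
Equation \eqref{eq:avg} is invariant under multiplication by positive constants. It therefore suffices to find $\delta>0$ such that solving up to time $\delta$ and then normalizing maps $\mathcal G_\epsilon$ into itself. Below, $o(1)$ refers to $\epsilon\to0$ and is uniform over $\mathcal G_\epsilon$.

\pfstep{Step~1: Closeness in low norms} If $\om\ge0$, $\|\om\|=1$ and $Q\le\lambda_1+\epsilon$, an eigenfunction expansion gives $\|\om-\phi_1\|\ls\sqrt\epsilon$. By interpolation, elements of $\mathcal G_\epsilon$ are $o(1)$ close to $\psi_*$ in $C^{2,\alpha}$. Proposition~\ref{prop:local} thus gives a solution on $[0,\delta]$, with $\delta$ and all bounds independent of $\epsilon$.

Since $Q$ stays in $[\lambda_1,\lambda_1+\epsilon]$, \eqref{eq:EZ} yields $\|\bo(\tau)-e^{-\lambda_1\tau}\phi_1\|=o(1)$ on $[0,\delta]$. Interpolating again, $e^{\lambda_1\tau}\bp-\psi_*=o(1)$ in $C^{2,\alpha}$. By Lemma~\ref{lem:action}(3), both $V=W-e^{-\lambda_1\tau}W_*$ and $d-d_*$ are $o(1)$ in $L^\infty$.

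\pfstep{Step~2: Recovering the high norm} The exponents in \eqref{eq:dtime} are strictly larger than those needed for \eqref{eq:dclose}. Hence, by interpolation, $d-d_*$ and $\nabla(d-d_*)$ are $o(1)$ in $\mathcal C^{1+\alpha}$. Now
\[
\rd_\tau V-\dv(d\nabla V)=e^{-\lambda_1\tau}\dv\big((d-d_*)\nabla W_*\big),
\]
so (b) gives $\|V(\delta)\|_{C^{3,\alpha}}=o(1)$.

For small $\epsilon$, the normalized state at time $\delta$ therefore satisfies the hypotheses of Proposition~\ref{prop:steady} with constant $K_*$, and lies in the ball of uniqueness. By \eqref{eq:high} its $C^{5,\alpha}$ norm is at most $K_1$. It is compatible and $Q$ has not increased, so it belongs to $\mathcal G_\epsilon$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: the corrector}\label{sec:corr}

From now on $\bp$ is any regular solution on $[0,\tau_1]$. The objects $\rho$, $T$, $P$, $S$, $\Lambda$ and $\mathcal L$ are those of $\bp(\tau)$. Constants may depend on this solution, but not on $\nu$. By compactness of $[0,\tau_1]$, the estimates of Section~\ref{sec:aa} and the coercivity of $\mathcal L$ hold uniformly.

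The period $T$ is Lipschitz in $(\tau,\rho)$ by Lemma~\ref{lem:action}, and $W\in\mathcal C^{3+\alpha}$. As a function of $(\tau,\rho)$, $\Lambda$ is therefore continuous and satisfies
\begin{equation}\label{eq:Lambda}
\Lambda\approx1,\qquad|\rd_\rho\Lambda|\ls1,\qquad|\rd_\tau\Lambda|\ls\rho^{-1}.
\end{equation}
Put $e=\rd_\tau\bo-\Delta\bo$. By \eqref{eq:dtomega} and \eqref{eq:W},
\begin{equation}\label{eq:e}
\mathcal L\,\rd_\tau\bp=P\Delta\bo,\qquad e=\Lambda(I-P)f,\qquad\text{where }f=\rd_\tau\bp-\Lambda^{-1}\Delta\bo .
\end{equation}

\begin{proposition}\label{prop:corr}
The function $\chi=Sf$ is bounded in $C^{0,1}(\overline D)$, vanishes on $\rd D$, is Lipschitz in $\tau$ with values in $H^{-1}$, and satisfies $\{\bo,\chi\}=e$.
\end{proposition}
\begin{proof}
The function $f$ is bounded in $C^{0,1}$, and it vanishes on $\rd D$ by compatibility. By Lemma~\ref{lem:angle} the same holds for $\chi$, and $\{\bo,\chi\}=\Lambda\{\bp,Sf\}=e$.

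Call a function \emph{admissible} if it is bounded in $C^{0,1}$ and Lipschitz in $\tau$ with values in $H^{-1}$. By Lemma~\ref{lem:angle}, $P$ and $S$ preserve admissibility. So does multiplication by $\Lambda^{\pm1}$. Indeed, Lipschitz functions are multipliers on $H^{-1}$, while \eqref{eq:Lambda} and Lemma~\ref{lem:action}(3) give
\[
|\Lambda(\tau,x)-\Lambda(\tau',x)|\ls|\tau-\tau'|\,\rho(\tau,x)^{-1},
\]
and $\rho^{-1}$ is bounded in $L^{3/2}\subset H^{-1}$.

The function $\Delta\bo$ is admissible, because $\bo$ is bounded in $C^{3,\alpha}$ and Lipschitz in $\tau$ with values in $H^1$. Next let $v=\rd_\tau\bp$, which is bounded in $C^2$. By \eqref{eq:e},
\[
\mathcal L(\tau)\big(v(\tau)-v(\tau')\big)=(P\Delta\bo)(\tau)-(P\Delta\bo)(\tau')-\big(\mathcal L(\tau)-\mathcal L(\tau')\big)v(\tau').
\]
By the preceding bounds and \eqref{eq:PS}, the right-hand side is $O(|\tau-\tau'|)$ in $H^{-1}$. Coercivity shows that $v$ is Lipschitz in $\tau$ with values in $H^1_0$. Thus $v$, $f$ and $\chi$ are admissible.
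\end{proof}

\section{Proof of Theorem~\ref{thm:main}: the modulated energy}\label{sec:energy}

We regard the solution $\om$ of \eqref{eq:NS} as a function of $\tau=\nu t$. Let $\mathcal K$ be the inverse of the Dirichlet operator $-\Delta$, and set
\[
\zeta=\om-\bo,\qquad\mathcal B=\Lambda^{-1}-\mathcal K .
\]
The operator $\mathcal B$ is symmetric. Since $\{\bp,\bo\}=0$ and $\nabla\bo=\Lambda\nabla\bp$, we have
\begin{equation}\label{eq:zeta}
\rd_\tau\zeta+\nu^{-1}\big(\{\bo,\mathcal B\zeta\}+\{\mathcal K\zeta,\zeta\}\big)=\Delta\zeta-e,\qquad\zeta|_{\rd D}=0 .
\end{equation}

\subsection{The Casimirs}
Let $m(\tau)=W(\tau,0)=\max\bo(\tau)$, which is a Lipschitz function. For $0\le c\le m$, define $\kappa(\tau,c)$ by $\kappa(\tau,W(\tau,\rho))=1/\Lambda(\tau,\rho)$. Extend it to $c\in\R$ by
\[
\kappa(\tau,c)=\kappa\big(\tau,(m-|c-m|)_+\big).
\]
We have $-\rd_\rho W\approx\rho$ and $m-W\approx\rho^2$, and $\rd_\tau W$ is bounded. By \eqref{eq:Lambda}, $\kappa$ is continuous, is locally Lipschitz away from the curve $c=m(\tau)$, and satisfies
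\begin{equation}\label{eq:kappa}
\kappa\approx1,\qquad|\rd_c\kappa|+|\rd_\tau\kappa|\ls1+|c-m|^{-1/2}.
\end{equation}
With primes denoting $\rd_c$, define $G$ and $\beta$ by
\[
G''=\kappa,\qquad \beta'=\sqrt\kappa,\qquad G=G'=\beta=0\ \text{ at }c=0 .
\]
Then $G'(\tau,\bo)=\bp$. By \eqref{eq:kappa}, $\kappa$ is Lipschitz in $\tau$ with values in $L^{3/2}_{\mathrm{loc}}$. So $G$ is differentiable in $C^1_{\mathrm{loc}}$ for almost every $\tau$, which justifies the chain rules below.

Fix also a sequence $g_j\in C_c^\infty((0,\infty))$ whose span is dense in $C_0((0,\infty))$, and let $G_j(c)=\int_0^cg_j$. Define
\begin{align*}
\mathcal H&=\int_D\big[G(\tau,\om)-G(\tau,\bo)\big]-\tfrac12\big(\|\nabla\psi\|^2-\|\nabla\bp\|^2\big)\\
&=\int_D\big[G(\tau,\bo+\zeta)-G(\tau,\bo)-G'(\tau,\bo)\zeta\big]-\tfrac12\ip{\mathcal K\zeta,\zeta},\\
\mathcal J_j&=\int_D\big[G_j(\bo+\zeta)-G_j(\bo)\big].
\end{align*}
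These are defined for every $\zeta\in L^2$, and $|\mathcal H|+\mathcal J_j^2\ls_j\|\zeta\|^2$.

\begin{lemma}\label{lem:coercive}
There is $N\in\mathbb N$ such that, for all $\tau\in[0,\tau_1]$ and $\|\zeta\|\le1/N$,
\[
\mathcal H+N\sum_{j\le N}\mathcal J_j^2\ge\frac1N\|\zeta\|^2 .
\]
\end{lemma}
\begin{proof}
Suppose that the inequality fails for each $N$, at some $(\tau^N,\zeta_N)$. Along a subsequence, $\tau^N\to\tau$ and $v_N=\zeta_N/\|\zeta_N\|\rightharpoonup v$ in $L^2$.

Since $\mathcal H\ge-C\|\zeta_N\|^2$, we have $\mathcal J_j/\|\zeta_N\|\to0$ for each $j$. As $\mathcal J_j=\ip{g_j(\bo),\zeta_N}+O(\|\zeta_N\|^2)$, it follows that $\ip{g_j(\bo(\tau)),v}=0$ for all $j$. Hence $Pv=0$.

By Taylor's formula,
\[
\int_D\kappa_Nv_N^2-\ip{\mathcal Kv_N,v_N}\le\frac2N,\qquad \kappa_N=2\int_0^1(1-\sigma)\kappa\big(\tau^N,\bo(\tau^N)+\sigma\zeta_N\big)\,d\sigma .
\]
Here $\kappa_N\approx1$ and $\kappa_N\to\Lambda(\tau)^{-1}$ in measure, so $\sqrt{\kappa_N}\,v_N\rightharpoonup\Lambda^{-1/2}v$. Since $\mathcal K$ is compact, we conclude that $\ip{\mathcal Kv,v}\ge\inf\kappa>0$ and $\int\Lambda^{-1}v^2\le\ip{\mathcal Kv,v}$.

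On the other hand, let $\phi=\mathcal Kv\neq0$. Then $Pv=0$ and \eqref{eq:stable} give
\[
\|\nabla\phi\|^2=\ip{v,(I-P)\phi}\le\|\Lambda^{-1/2}v\|\,\|\Lambda^{1/2}(I-P)\phi\|<\|\Lambda^{-1/2}v\|\,\|\nabla\phi\| .
\]
Thus $\ip{\mathcal Kv,v}=\|\nabla\phi\|^2<\int\Lambda^{-1}v^2$, a contradiction.
\end{proof}

\subsection{Differential inequalities}

\begin{lemma}\label{lem:H}
There is $c_0>0$ such that, for almost every $\tau$,
\begin{align}
\frac{d\mathcal H}{d\tau}&\le-c_0\|\nabla\zeta\|^2-\ip{\mathcal B\zeta,e}+C\|\zeta\|\|\nabla\zeta\|,\label{eq:dH}\\
\Big|\frac{d\mathcal J_j}{d\tau}\Big|&\ls_j\|\nabla\zeta\|^2+\|\nabla\zeta\| .\label{eq:dJ}
\end{align}
\end{lemma}
\begin{proof}
\pfstep{Step~1: Exact identities} We have
\[
\frac d{d\tau}\int G(\tau,\om)=\int(\rd_\tau G)(\tau,\om)-\|\nabla\beta(\tau,\om)\|^2,\qquad\frac12\frac d{d\tau}\|\nabla\psi\|^2=-\|\om\|^2,
\]
because the transport term drops out and $G'(\tau,0)=0$. The same identities hold for $\bo$, because $e$ is orthogonal to functions of $\bp$.

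In the same way,
\[
\frac{d\mathcal J_j}{d\tau}=-\int\big[g_j'(\om)|\nabla\om|^2-g_j'(\bo)|\nabla\bo|^2\big],
\]
which gives \eqref{eq:dJ} by Poincar\'e's inequality.

Let $b=\beta(\om)-\beta(\bo)\in H^1_0$. The vector field $\nabla\beta(\bo)=\Lambda^{-1/2}\nabla\bo$ is Lipschitz, so $\Delta\beta(\bo)$ is bounded. Subtracting the two sets of identities and integrating by parts, we obtain
\begin{equation}\label{eq:dHexact}
\frac{d\mathcal H}{d\tau}=-\|\nabla b\|^2+2\ip{\Delta\beta(\bo),b}+\int\big[\rd_\tau G(\om)-\rd_\tau G(\bo)\big]+2\ip{\bo,\zeta}+\|\zeta\|^2 .
\end{equation}

\pfstep{Step~2: Quadratic terms} Put $r=|x-x_{\bp}|$, so that $m-\bo\approx r^2$ and $|\nabla\bo|\ls r$. For real $y\ne0$ and $z$ we have $\int_0^1|y+\sigma z|^{-1/2}d\sigma\ls|y|^{-1/2}$. By \eqref{eq:kappa}, both $H=\beta$ and $H=\rd_\tau G$ therefore satisfy
\[
|H'(\om)-H'(\bo)|\ls\frac{|\zeta|}r,\qquad|H(\om)-H(\bo)-H'(\bo)\zeta|\ls\frac{\zeta^2}r .
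\]
Since $1/r=\dv\big((x-x_{\bp})/r\big)$, we have $\int\zeta^2/r\le2\|\zeta\|\|\nabla\zeta\|$. Moreover,
\[
\nabla b=\beta'(\om)\nabla\zeta+\big(\beta'(\om)-\beta'(\bo)\big)\nabla\bo=\beta'(\om)\nabla\zeta+O(|\zeta|),
\]
so $\|\nabla b\|^2\ge c_0\|\nabla\zeta\|^2-C\|\zeta\|^2$. Hence \eqref{eq:dHexact} gives
\begin{gather*}
\frac{d\mathcal H}{d\tau}\le-c_0\|\nabla\zeta\|^2+\ip{\mathcal R,\zeta}+C\|\zeta\|\|\nabla\zeta\|,\\
\mathcal R=2\beta'(\bo)\Delta\beta(\bo)+(\rd_\tau G')(\bo)+2\bo .
\end{gather*}

\pfstep{Step~3: The linear term} Differentiating $\bp=G'(\tau,\bo)$ in $x$ and in $\tau$ gives
\[
-\bo=\kappa\Delta\bo+\kappa'|\nabla\bo|^2,\qquad \rd_\tau\bp=\rd_\tau G'+\kappa\,\rd_\tau\bo,
\]
where $\kappa=\kappa(\tau,\bo)=\Lambda^{-1}$. Also $2\beta'\Delta\beta(\bo)=2\kappa\Delta\bo+\kappa'|\nabla\bo|^2$. Therefore
\[
\mathcal R=-\Lambda^{-1}e+\rd_\tau\bp+\bo .
\]
Since $\bo$ vanishes on $\rd D$, we have $\mathcal Ke=\rd_\tau\bp+\bo$. Thus $\mathcal R=-\mathcal Be$, which proves \eqref{eq:dH}.
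\end{proof}

The corrector removes the linear term in \eqref{eq:dH}.

\begin{lemma}\label{lem:chi}
For almost every $\tau$,
\[
\nu\frac d{d\tau}\ip{\zeta,\chi}\le\ip{\mathcal B\zeta,e}+C(\|\zeta\|+\nu)\|\nabla\zeta\| .
\]
\end{lemma}
\begin{proof}
Test \eqref{eq:zeta} with $\chi\in H^1_0$, and use $\{\bo,\chi\}=e$. This gives
\[
\nu\frac d{d\tau}\ip{\zeta,\chi}=\ip{\mathcal B\zeta,e}-\ip{\{\mathcal K\zeta,\zeta\},\chi}+\nu\big(\ip{\zeta,\rd_\tau\chi}-\ip{\nabla\zeta,\nabla\chi}-\ip{e,\chi}\big).
\]
The last term vanishes, since $\ip{e,\chi}=\frac12\int\{\bo,\chi^2\}=0$. The second term is at most $\|\chi\|_{L^\infty}\|\nabla\mathcal K\zeta\|\|\nabla\zeta\|\ls\|\zeta\|\|\nabla\zeta\|$. The two remaining terms are $O(\nu\|\nabla\zeta\|)$ by Proposition~\ref{prop:corr}.
\end{proof}

\section{Proof of Theorems~\ref{thm:avg} and~\ref{thm:main}: putting everything together}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{thm:avg} and~\ref{thm:main}]
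\pfstep{Step~1: The estimate \eqref{eq:main}} Let $\bp$ be any regular solution on $[0,\tau_1]$. Take $N$ from Lemma~\ref{lem:coercive} and define
\[
\mathcal E=\mathcal H+N\sum_{j\le N}\mathcal J_j^2+\nu\ip{\zeta,\chi}+C_0\nu^2 .
\]
If $C_0$ is large, then $\mathcal E\approx\|\zeta\|^2+\nu^2$ whenever $\|\zeta\|\le1/N$. When we add the inequalities of Lemmas~\ref{lem:H} and~\ref{lem:chi}, the terms $\ip{\mathcal B\zeta,e}$ cancel. We are left with
\[
\frac{d\mathcal E}{d\tau}\le-c_0\|\nabla\zeta\|^2+C\|\zeta\|\|\nabla\zeta\|^2+C(\|\zeta\|+\nu)\|\nabla\zeta\| .
\]
Hence there is $\eta_0\in(0,1/N]$ such that
\[
\frac{d\mathcal E}{d\tau}+\frac{c_0}2\|\nabla\zeta\|^2\le C\mathcal E\qquad\text{as long as }\|\zeta\|\le\eta_0 .
\]
The function $\mathcal E$ is continuous up to $\tau=0$, and locally absolutely continuous for $\tau>0$. Gr\"onwall's inequality gives \eqref{eq:main} on every interval $[0,\tau]$ on which $\|\zeta\|\le\eta_0$. If $\nu+\|\zeta(0)\|$ is small, that estimate implies $\|\zeta\|\le\eta_0/2$ on the same interval. By continuity, \eqref{eq:main} holds on all of $[0,\tau_1]$.

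\pfstep{Step~2: The averaged equation} By Step~1, two regular solutions with the same data are both the limit of the solutions of \eqref{eq:NS} with $\om_{\mathrm{in}}=\om_0$. They therefore coincide.

Proposition~\ref{prop:local} with $\psi_*=\psi_0$ gives local existence. The final state of a regular solution is stable and compatible, so the construction can be restarted from it. The pieces join to a regular solution, because \eqref{eq:W} makes $\rd_\tau W$ and $\rd_\tau\nabla W$ match at the junction. This gives the maximal solution. Together with Proposition~\ref{prop:global}, this proves Theorem~\ref{thm:avg}, and Step~1 is then Theorem~\ref{thm:main}(1).

\pfstep{Step~3: Optimality} Suppose that $\sup_\tau\|\zeta\|=o(\nu)$ along a sequence. Write $\{\mathcal K\zeta,\zeta\}$ in divergence form. Then every term of \eqref{eq:zeta} other than $e$ tends to zero in the sense of distributions. Hence $e=0$, which is Theorem~\ref{thm:main}(2).

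\pfstep{Step~4: Convergence for all time} By \eqref{eq:EZ} and the corresponding identity for \eqref{eq:NS},
\[
\|\om(\tau)\|+\|\bo(\tau)\|\le e^{-\lambda_1\tau}(\|\om_{\mathrm{in}}\|+\|\om_0\|).
\]
If $\tau_*=\infty$, we use this bound for $\tau\ge\tau_1$ and \eqref{eq:main} for $\tau\le\tau_1$. Letting first $\nu+\|\om_{\mathrm{in}}-\om_0\|\to0$ and then $\tau_1\to\infty$ proves Theorem~\ref{thm:main}(3).
\end{proof}

\end{document}
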